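\documentclass{article}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\RR}{\mathbb R}
\newcommand{\one}{\mathbf 1}
\newcommand{\HH}{\mathscr H}
\DeclareMathOperator{\Op}{Op}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\supp}{supp}
\title{Quantum ergodicity for pairs of spectral projections}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle
\begin{abstract}
We determine the classical dynamics that governs a pair of spectral projections whose phase space domains have crossing boundaries. It is an explicit Markov chain on the intersection of the boundaries, and each step takes time $\log(1/h)$. Assuming that different paths of the chain do not recombine, we prove an Egorov-type theorem on this time scale and a quantum ergodicity theorem for the principal vectors of the pair. The results cover partial Bergman projections on closed K\"ahler manifolds and Slepian's space and frequency limiting operators. For a convex domain and a ball of frequencies, the chain is the billiard.
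\end{abstract}
\tableofcontents

\section{Introduction}
Let $(M,\omega)$ be a closed K\"ahler manifold of complex dimension $n$ with a prequantum line bundle $L$. Put $h=1/k$, and let $\Op(u)$ be the Berezin--Toeplitz operator with symbol $u$ on $\mathcal H_h=H^0(M,L^{\otimes k})$. If $A$ quantizes a real function $F$, the domain $\{F\ge0\}$ is quantized by the partial Bergman projection $P=\one_{[0,\infty)}(A)$ \cite{ZZ}. When $F$ generates a holomorphic circle action, Shabtai \cite{Sh} showed that the off-diagonal part of $P$ lives on the orbits in $\{F=0\}$, along which it behaves like the Cauchy--Szeg\H o projection. He also showed that $\|PQ\|=O(h^\infty)$ if $Q$ quantizes a disjoint domain $\{G\ge0\}$.

This article concerns domains whose boundaries cross. The relative position of $P$ and $Q$ is then described by
\[T=1-(P-Q)^2,\]
which commutes with both projections and equals $PQP$ on the range of $P$ \cite{Ha}. Its eigenvalues in $(0,1)$ are the squared cosines of the principal angles between the two ranges. We call the corresponding eigenvectors \emph{principal vectors}. In the Euclidean analogue, $P$ limits frequency and $Q$ limits position. The principal vectors are then Slepian's generalized prolate functions \cite{Sl}, and they are also the entanglement modes of a Fermi gas \cite{LSS}.

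Much is known about the eigenvalues. For spin operators and integrable systems, see \cite{Sh2,Sh3,Sh4}. In Euclidean space they are counted by the Landau--Widom--Sobolev formula \cite{LW,So}; recent work includes \cite{DL,KL,MZ}. The eigenvectors are understood for intervals and balls, where a differential operator commutes with $P$ and $Q$ \cite{Sl}. We know of no earlier result that attaches a dynamical system to a general pair, or that describes the distribution of its individual principal vectors. Our goal is to do both.

\subsection{Main results}
We treat two settings at once.
\begin{itemize}
\item[(K)] $M$ is as above, $A=\Op(F+hF_1)$ and $B=\Op(G+hG_1)$. The real functions $F_1,G_1$ may depend on $h$, but stay bounded in $C^\infty$. Zero is a regular value of $F$ and $G$, and the zero sets meet transversally along $\Sigma\neq\emptyset$.
\item[(S)] $M=\RR^{2n}$, $\mathcal H_h=L^2(\RR^n)$, and $\Op$ is the Weyl quantization. Let $\Gamma$ be a bounded smooth domain. Let $\Omega$ be a bounded Lipschitz domain whose boundary is smooth outside a closed set of $(n-1)$-dimensional measure zero. Take $A=F(hD)$, where $F$ is a smooth defining function of $\Gamma$, positive inside and constant near infinity. Take $B=G(x)$, where $G$ is the signed distance to $\partial\Omega$, positive inside and truncated to be bounded. Let $\Sigma$ be the smooth part of $\partial\Omega\times\partial\Gamma$.
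\end{itemize}
In both cases $P=\one_{[0,\infty)}(A)$ and $Q=\one_{[0,\infty)}(B)$. The sign of the Poisson bracket is fixed by \eqref{calc} below. We write
\[\Sigma_\pm=\Sigma\cap\{\pm\{F,G\}>0\},\qquad \Lambda=\log(1/h),\qquad N=(2\pi h)^{1-n}.\]
Let $\lambda=|\omega^{n-1}|/(n-1)!$ be the symplectic volume on $\Sigma$, and let $\mu=\lambda/\lambda(\Sigma)$.

We now define a Markov chain on $\Sigma$. Let $\gamma$ be the orbit of $z\in\Sigma_+$ under the Hamiltonian flow of $F$. If $\gamma$ is not periodic, parametrize it by the time $r$. If it has period $t_\gamma$, use $r=\tan(\pi t/t_\gamma)$, placing $r=\infty$ at a point where $G<0$. For almost every $z$, the set $\mathcal E=\{r:G>0\}$ is a locally finite union of intervals, whose endpoints lie alternately in $\Sigma_+$ and $\Sigma_-$. The function
\begin{equation}\label{Phi}
\Phi(\zeta)=\exp\int_{\mathcal E}\Big(\frac1{r-\zeta}-\frac r{1+r^2}\Big)dr,\qquad \operatorname{Im}\zeta>0,
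\end{equation}
extends meromorphically to $\mathbb C$. It has simple poles at the left endpoints and simple zeros at the right endpoints. At each endpoint, let $m$ be the modulus of the residue of whichever of $\Phi,1/\Phi$ has a pole there. The chain jumps from $z$ to $z'\in\gamma\cap\Sigma_-$ with probability
\begin{equation}\label{prob}
p(z,z')=\frac{m(z)\,m(z')}{(r(z)-r(z'))^2}.
\end{equation}
From $z\in\Sigma_-$ it jumps to $\Sigma_+$ by the same rule, with $F$ and $G$ exchanged. Set $\mathcal Mu(z)=\sum_{z'}p(z,z')u(z')$. Lemma \ref{chain} shows that $\mathcal M$ is a Markov operator preserving $\mu$.

We make three assumptions.
\begin{itemize}
\item[(A1)] $\{F,G\}\ne0$ at Lebesgue almost every point of $\Sigma$.
\item[(A2)] For each of the two observables, either almost no point of $\Sigma$ is periodic for its flow, or the operator has no spectrum in $[-\epsilon h,\epsilon h]$ for some fixed $\epsilon>0$.
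\item[(A3)] For almost every $z$, distinct paths of the chain that start at $z$ and have the same length end at distinct points.
\end{itemize}
Assumption (A2) always holds in (S). It also holds for a generator of a holomorphic circle action, as in \cite{Sh}: one moves the level to the middle of a spectral gap, which does not change the projection. Assumption (A3) is automatic when almost every orbit through $\Sigma$ meets it only twice.

Fix a compact interval $J\subset\RR$ of positive length. Let $\psi_1,\dots,\psi_d$ be any orthonormal eigenbasis of $T$ for its eigenvalues of the form
\[t_j=(1+e^{-2\pi\kappa_j})^{-1},\qquad \kappa_j\in J.\]
Write $u_{jl}=\langle\Op(u)\psi_l,\psi_j\rangle$. Our first result says that the unitary group with eigenvalues $e^{i\tau\kappa_j}$ runs the chain, at one step per time $\Lambda$.

\begin{theorem}\label{egorov}
Assume (A1)--(A3). For $u,v\in C_b^\infty(M)$ and $\sigma\ge0$,
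\[\lim_{h\to0}\frac1d\sum_{j,l}e^{i\sigma\Lambda(\kappa_l-\kappa_j)}u_{jl}v_{lj}
=\int_0^1\!\!\int_\Sigma\big(\mathcal M^{\lfloor s+\sigma\rfloor}u\big)\,v\,d\mu\,ds.\]
\end{theorem}

Let $\mathbb E$ be the orthogonal projection of $L^2(\Sigma,\mu)$ onto the functions that are constant on $\gamma\cap\Sigma$ for almost every orbit $\gamma$ of either flow. We call $(F,G)$ \emph{jointly ergodic} if these functions are constant. This holds if one of the flows is ergodic on its zero level, but it is a much weaker condition.

\begin{theorem}\label{qe}
Assume (A1)--(A3). For $u\in C_b^\infty(M)$,
\begin{equation}\label{var}
\lim_{\epsilon\to0}\limsup_{h\to0}\frac1d\sum_{|\kappa_j-\kappa_l|\le\epsilon/\Lambda}|u_{jl}|^2=\|\mathbb Eu\|^2_{L^2(\mu)}.
\end{equation}
If $(F,G)$ is jointly ergodic, then
\begin{equation}\label{shn}
\lim_{h\to0}\frac1d\sum_{j=1}^d\Big|\langle\Op(u)\psi_j,\psi_j\rangle-\int_\Sigma u\,d\mu\Big|^2=0.
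\end{equation}
\end{theorem}

\begin{remark}
The basis can be chosen so that half of its vectors are the eigenvectors of $PQP$, or of $QPQ$. Hence \eqref{shn} holds for those as well. The proof also gives $d\sim\pi^{-1}|J|\lambda(\Sigma)N\Lambda$, which in (S) is the known count \cite{So}.
\end{remark}

\begin{corollary}\label{billiard}
In (S), let $n\geq2$, let $\Gamma$ be a ball and let $\Omega$ be convex. Then Theorem \ref{egorov} holds, and $\mathcal M^2$ acts on $\Sigma_+$ by composition with the billiard map of $\Omega$. If the billiard is ergodic, for example if $\Omega$ is a Bunimovich stadium \cite{Bu}, then \eqref{shn} holds. In particular, along a subfamily of density one, $|\psi_j|^2dx$ converges to the normalized surface measure on $\partial\Omega$.
\end{corollary}

The proof follows wave packets. Near $\Sigma_+$ the evolution is a dilation, which squeezes a packet towards $\{F=0\}$. Within time $\Lambda$ the packet reaches the scale $|F|\sim h$ and spreads along an orbit. There $P$ acts as the Cauchy--Szeg\H o projection, which is the mechanism found in \cite{Sh}. This refocuses the packet at the points of $\Sigma_-$ on that orbit, with probabilities \eqref{prob}.

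Several ingredients are classical. The Mellin transform was used near a crossing in \cite{LW}. The Hilbert transform on several intervals was diagonalized in \cite{KP}, and the resulting flow was found in \cite{CH}. Our treatment of it uses the spectral measures of Clark \cite{Cl}. Swingle \cite{Sw} proposed viewing a Fermi surface as a family of one-dimensional systems. Passing from Theorem \ref{egorov} to Theorem \ref{qe} is the usual argument for quantum ergodicity \cite{Shn,Ze}. Branching dynamics appears in quantum ergodicity for ray-splitting \cite{JSS} and for graphs \cite{AL}.

\section{Billiards and a product of spheres}
\begin{proof}[Proof of Corollary \ref{billiard}]
Let $\Gamma$ be the unit ball. Then $\{F,G\}$ is a positive multiple of $\xi\cdot\mathbf n(x)$, where $\mathbf n$ is the inner normal. So (A1) holds, and $\Sigma_+$ consists of the inward unit vectors at $\partial\Omega$. The flow of $F$ moves $x$ along the line with direction $\xi$. The flow of $G$ moves $\xi$ along the line with direction $\mathbf n(x)$. By convexity almost every orbit through $\Sigma$ meets it twice, so the chain is deterministic. The first step crosses a chord of $\Omega$, and the second reflects $\xi$.

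The measure $\mu$ is proportional to $|\xi\cdot\mathbf n(x)|$ times the product of the surface measures. Thus joint ergodicity is ergodicity of the billiard, and the projection of $\mu$ to $\partial\Omega$ is uniform. Now apply the two theorems.
\end{proof}
If $\Gamma$ is another smooth strictly convex body, the same argument gives the Minkowski billiard \cite{GT}.

The next example shows that quantum ergodicity can hold when neither flow is chaotic. Let $M=S^2\times S^2$, with points $(x,y)$, and let $F=x_3$. This generates a holomorphic circle action; we place the level of $A$ in a spectral gap. Near the circle $\{x_1=0\}$ in the first sphere, use the Darboux coordinates $(\theta,x_1)$ and put
\[G=x_1-\epsilon\chi(x_1)\big(k_1(\theta)y_1+k_2(\theta)y_2\big).\]
Here $\chi$ is a cutoff equal to $1$ near $0$. The bump functions $k_1,k_2$ have integral one, and are supported in the two arcs into which $\{x_3=0\}$ cuts that circle.

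For small $\epsilon$, each of $\Sigma_\pm$ is a copy of the second sphere. Along the two arcs, the flow of $G$ rotates $y$ by rotations $R_1,R_2$. These have perpendicular axes and the same angle, which is proportional to $\epsilon$. Choose $\epsilon$ so that the cosine of this angle is transcendental. Then $R_1,R_2$ generate a free group \cite{TW}, which is necessarily dense in $SO(3)$.

Up to relabelling, two steps of the chain send $y$ to $(R_2R_1)^jR_2y$ for some $j\in\mathbb Z$. Freeness gives (A2) for $G$, and also (A3). Density gives joint ergodicity. So \eqref{shn} holds, although on the zero levels the flow of $F$ is periodic and that of $G$ is quasi-periodic.

\section{The support of principal vectors}
\subsection{The calculus}
Write $\|\cdot\|_1$ and $\|\cdot\|_2$ for the trace and Hilbert--Schmidt norms. We use the following standard facts; see \cite{Ch,LF} for (K) and \cite{Zw} for (S). The families $\Op(u_h)+O(h^\infty)$, with $u_h$ bounded in $C_b^\infty$, form an algebra $\mathcal A$, and
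\begin{equation}\label{calc}
\begin{gathered}
\Op(u)\Op(v)=\Op(uv)+O(h),\qquad \|\Op(u)\|\le\sup|u|+o(1),\\
[\Op(u),\Op(v)]=ih\Op(\{u,v\})+O(h^2).
\end{gathered}
\end{equation}
For compactly supported $u$, we have $\|\Op(u)\|_1=O(h^{-n})$ and $(2\pi h)^n\Tr\Op(u)\to\int u\,|\omega^n|/n!$. Elliptic elements have microlocal inverses. Conjugation by $e^{itA/h}$ or $e^{itB/h}$ preserves $\mathcal A$ and transports symbols by the flow, locally uniformly in $t$ (Egorov's theorem).

Let $M'=M$ in (K). In (S), let $M'$ be the set of $(x,\xi)$ such that $x$ lies in a neighbourhood of the smooth part of $\partial\Omega$ on which $G$ is smooth. We use the calculus for $B$ only next to operators compactly supported in $M'$. There $G$ can be replaced by a smooth function, at a cost $O(h^\infty)$. Elsewhere we need only $[A,B]=O(h)$ and $[\Op(u),B]=O(h)$ for $u\in C_c^\infty$, and these hold because $G$ is Lipschitz.

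We also use two facts about bounded operators. If $S_1,S_2$ are self-adjoint, with spectra in half-lines at distance $\delta$ from each other, then
\begin{equation}\label{syl}
\|Z\|\le\delta^{-1}\|S_1Z-ZS_2\|.
\end{equation}
For self-adjoint $S$, Fourier inversion gives
\begin{equation}\label{comm}
\begin{gathered}
\|[\phi(S),Z]\|\le C\|\widehat{\phi'}\|_{L^1}\|[S,Z]\|,\\
\|[\phi(S),Z]-\phi'(S)[S,Z]\|\le C\|\widehat{\phi''}\|_{L^1}\|[S,[S,Z]]\|.
\end{gathered}
\end{equation}

\subsection{Localization on $\Sigma$}
Let $\nu=\delta(F)\delta(G)|\omega^n|/n!$, a smooth positive measure on $\Sigma$.

\begin{lemma}\label{weyl}
Let $u\in C_c^\infty(M')$ and $a,b\ge h$. Then
\[\|\one_{|A|\le a}\Op(u)\one_{|B|\le b}\|_2^2\le C_uh^{-n}ab.\]
If $a,b\to0$, one can take $C_u=C\int_\Sigma|u|^2d\nu+o(1)$, where $C$ depends only on a compact set containing $\supp u$.
\end{lemma}
\begin{proof}
By a partition of unity, $u$ may be assumed to have small support. Suppose first that $dF\wedge dG\ne0$ there. Put $\mathcal U=e^{i\tau B}e^{i\sigma A}$ and $\rho=|(\sigma,\tau)|$. We claim that for $Z\in\mathcal A$ supported in this small set, and $\rho\le t_0/h$ with $t_0$ small,
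\begin{equation}\label{decay}
|\Tr(\mathcal UZ)|\le C_jh^{-n}(1+\rho)^{-j}\quad\text{for every }j.
\end{equation}
Choose $D\in\mathcal A$ whose symbol has Poisson bracket at least $1$ with $(\sigma F+\tau G)/\rho$ on that set. By Egorov's theorem, $\mathcal U^{-1}D\,\mathcal U-D=h\rho S$, where $S$ is bounded in $\mathcal A$ and uniformly elliptic there. Write $Z=SZ_1+O(h^\infty)$. Since $\Tr[D,\mathcal UZ_1]=0$,
\[\Tr(\mathcal UZ)=-\rho^{-1}\Tr\big(\mathcal U\,h^{-1}[D,Z_1]\big)+O(h^\infty).\]
Iterating proves \eqref{decay}.

Take a Schwartz function $\phi\ge\one_{[-1,1]}$ with $\supp\hat\phi\subset[-t_0/2,t_0/2]$. The squared norm in the lemma is at most
\[\frac{ab}{4\pi^2}\iint\hat\phi(a\sigma)\hat\phi(b\tau)\Tr\big(e^{i\sigma A}\Op(u)e^{i\tau B}\Op(u)^*\big)d\sigma\,d\tau.\]
By Egorov's theorem the trace has the form \eqref{decay}, which gives the first bound. For fixed $(\sigma,\tau)$, the trace times $(2\pi h)^n$ tends to $\int e^{i\sigma F+i\tau G}|u|^2$. Dominated convergence and Fourier inversion give the second bound.

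In the remaining case, $F$ or $G$ is bounded away from zero on $\supp u$. If the corresponding spectral window is narrow, the norm is $O(h^\infty)$. Otherwise drop that window and argue in the same way with the other operator alone.
\end{proof}

For a bounded interval $J$, let $\Pi_J$ be the spectral projection of $T$ for the set $\{(1+e^{-2\pi\kappa})^{-1}:\kappa\in J\}$. Let $\mathcal B=\{s\in\RR:|s|\notin[he^{\sqrt\Lambda},e^{-\sqrt\Lambda}]\}$.

\begin{lemma}\label{support}
Assume (A1), and let $\Pi=\Pi_J$.
\begin{enumerate}
\item The rank of $\Pi$ is $O(N\Lambda)$.
\item The range of $\Pi$ has a subspace of codimension $o(N\Lambda)$ whose unit vectors $y$ satisfy $\|\one_{\mathcal B}(A)y\|+\|\one_{\mathcal B}(B)y\|\to0$ uniformly.
\item For every $\delta>0$ there is a compact set $\mathcal C\subset\Sigma_+\cup\Sigma_-$ with the following property. If $u\in C_b^\infty(M)$ vanishes near $\mathcal C$ and $|u|\le1$, then $\|\Op(u)\Pi\|_2^2\le\delta N\Lambda$ for small $h$.
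\end{enumerate}
\end{lemma}
\begin{proof}
We have $T(1-T)=[P,Q][P,Q]^*$. Hence $\|Z\Pi\|_2\le C\|Z[P,Q]\|_2$ for every $Z$.

Let $\phi,\tilde\phi\in C_c^\infty(0,\infty)$, with $\tilde\phi=1$ on $\supp\phi$. Let $h\le a\le 1$ and $b=h/a$. Then
\[\tilde\phi(A/a)[P,Q]=\tilde\phi(A/a)Q(1-P)=-\tilde\phi(A/a)(1-Q)(1-P).\]
Also $\|[B,\tilde\phi(A/a)]\|\le Cb$ by \eqref{comm}. So \eqref{syl} gives
\[\|\one_{|B|\ge Rb}\,\tilde\phi(A/a)[P,Q]\|\le C/R.\]
Insert a dyadic decomposition in $B$ and apply Lemma \ref{weyl}:
\begin{equation}\label{dyad}
\|\phi(A/a)\Op(u)\tilde\phi(A/a)[P,Q]\|_2\le C\sum_{l\ge0}2^{-l}(C_uN2^l)^{1/2}\le C(C_uN)^{1/2}.
\end{equation}
If $a,b\to0$, dominated convergence in $l$ allows the second value of $C_u$. The same estimates hold for cutoffs on the negative axis.

In (K), take $u=1$. Each dyadic shell of the spectrum of $A$ then contributes $O(N)$ to $\|[P,Q]\|_2^2$. So does the window $|A|\le h$, by Lemma \ref{weyl}. The same is true for $B$.

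In (S), the Fourier transforms of $\one_\Gamma$ and $\one_\Omega$ have squared $L^2$ norm $O(1/R)$ outside the ball of radius $R$. Integrating the square of the kernel of $[P,Q]$ gives, for a small fixed $\epsilon_0$,
\begin{equation}\label{euc}
\|\alpha(x)[P,Q]\|_2^2\le CN\int_{|G|<\epsilon_0}\frac{|\alpha|^2}{h+|G|}\,dx+CN\sup|\alpha|^2.
\end{equation}
The analogous bound holds for $\alpha(hD)$. So the conclusion about shells is the same.

This proves item 1. It also shows that $\Pi(\one_{\mathcal B}(A)+\one_{\mathcal B}(B))\Pi$ has trace $O(N\sqrt\Lambda)$. The spectral subspace of this operator below $\Lambda^{-1/4}$ gives item 2.

For item 3, first let $u\in C_c^\infty(M')$. Take a smooth quadratic partition of unity $\sum\phi_j^2=1$ adapted to the shells. Outside $\mathcal B$, the operators $\phi_j(A)$ commute with $\Op(u)$ up to $O(e^{-\sqrt\Lambda})$. By item 2, the shells in $\mathcal B$ contribute $o(N\Lambda)$. Summing \eqref{dyad} over the others gives
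\[\limsup\,(N\Lambda)^{-1}\|\Op(u)\Pi\|_2^2\le C\int_\Sigma|u|^2d\nu.\]
By item 2, this limit is zero if $u$ vanishes near $\overline\Sigma$. In (S), \eqref{euc} makes it arbitrarily small for a cutoff to a small neighbourhood of the singular part of $\partial\Omega$. By (A1), the same is true for a cutoff to a small neighbourhood of the remaining zeros of $\{F,G\}$ in $\Sigma$. If $\mathcal C$ is large enough, $|u|^2$ is dominated by the sum of the squares of three cutoffs of these kinds. Now use \eqref{calc} and item 1.
\end{proof}

\section{Fourier theory along an orbit}
\subsection{The half-line}\label{half}
On $L^2(\RR)$, let $P_0=\one_{x>0}$, let $Q_0=\one_{D>0}$ be the Cauchy--Szeg\H o projection, and let $T_0=1-(P_0-Q_0)^2$. Write
\[f_\ell(x)=e^{\ell/2}f(e^\ell x).\]
Expand $f$ in the functions $x_\pm^{-1/2+i\kappa}$, $\kappa\in\RR$. The functions $(x+i0)^{-1/2+i\kappa}$ and $(x-i0)^{-1/2+i\kappa}$ are, respectively, fixed and annihilated by $Q_0$. It follows that $P_0$ and $Q_0$ act as smooth $2\times2$ matrix functions of $\kappa$, and that $T_0$ acts as the scalar $(1+e^{-2\pi\kappa})^{-1}$.

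Fix a bounded open interval $J'\supset J$. Choose a smooth, strictly increasing function $\mathsf k$ on $[0,1]$ such that $\mathsf k((1+e^{-2\pi\kappa})^{-1})=\kappa$ for $\kappa\in J'$. Put $K=\mathsf k(T)$ and $K_0=\mathsf k(T_0)$. On the spectral subspace of $K_0$ for $J'$,
\begin{equation}\label{dil}
e^{i\tau K_0}f=f_\tau.
\end{equation}
Replacing $P_0$ by $1-P_0$ replaces $T_0$ by $1-T_0$, and so reverses the dilation.

Let $\mathcal D$ be the dense part of this subspace on which the two coefficients belong to $C_c^\infty(J')$. Let $\|f\|_*$ be their $C^2$ norm. The space $\mathcal D$ is preserved by $P_0$ and $Q_0$, and $\|e^{isT_0}f\|_*\le C(1+s^2)\|f\|_*$. The Fourier transform acts on the coefficients by a smooth matrix and $\kappa\mapsto-\kappa$. Therefore
\begin{equation}\label{tails}
\|\one_{|x|\le e^{-R}}f\|+\|\one_{|D|\le e^{-R}}f\|\le CR^{-2}\|f\|_*\qquad(f\in\mathcal D,\ R\ge1).
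\end{equation}

\subsection{A union of intervals}
Let $\mathcal E\subset\RR$ be a locally finite union of intervals with disjoint closures. Assume that it has the same asymptotic density at $+\infty$ and at $-\infty$. Denote left endpoints by $\alpha$ and right endpoints by $\beta$. The function $\Phi$ of \eqref{Phi} maps the upper half-plane into itself. On $\RR$ it is real, and it is negative exactly on the interior of $\mathcal E$. Define
\[V_\beta f(r)=\frac{\Phi(r)\,f(\Phi(r))}{(r-\beta)\sqrt{\Phi'(\beta)}}.\]

\begin{lemma}\label{intervals}
We have $\sum_\alpha p(\beta,\alpha)=1=\sum_\beta p(\beta,\alpha)$. The map $V_\beta$ is an isometry of $L^2(\RR)$, and
\[V_\beta Q_0=Q_0V_\beta,\qquad V_\beta(1-P_0)=\one_{\mathcal E}V_\beta.\]
As $R\to\infty$, the following hold for $f\in L^2(\RR)$.
\begin{enumerate}
\item $V_\beta f_R-(f^\beta)_R(\cdot-\beta)\to0$, where $f^\beta$ is a fixed unitary dilate of $f$.
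\item Near each $\alpha$, $V_\beta f_{-R}-(f^\alpha)_R(\cdot-\alpha)\to0$ in $L^2$. Here $f^\alpha$ depends linearly on $f$, and $\|f^\alpha\|^2=p(\beta,\alpha)\|f\|^2$.
\end{enumerate}
\end{lemma}
\begin{proof}
The density assumption gives $\log|\Phi(iR)|=o(\log R)$. So the Nevanlinna representations of $\Phi$ and $-1/\Phi$ have no linear term. Differentiating the first at $\beta$ gives
\[\frac1{m(\beta)}=\Phi'(\beta)=\sum_\alpha\frac{m(\alpha)}{(\alpha-\beta)^2}.\]
This is the first identity. The second follows in the same way from $-1/\Phi$.

For all but at most one real $y\neq 0$, the function $1/(y-\Phi)$ also has no linear term. Differentiating it at $\beta$ gives
\[\frac{\Phi'(\beta)}{y^2}=\sum_{\Phi(r)=y}\frac1{\Phi'(r)(r-\beta)^2}.\]
The substitution $y=\Phi(r)$ now shows that $V_\beta$ is an isometry.

If $\operatorname{Im}w<0$, then $\Phi/(\Phi-w)$ is bounded and holomorphic in the upper half-plane, and it vanishes at $\beta$. So $V_\beta$ sends the Cauchy kernel $1/(y-w)$ into the Hardy space. The same argument applies in the lower half-plane. Since these kernels span the two Hardy spaces, $V_\beta$ commutes with $Q_0$. The other relation is immediate.

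It suffices to prove the limits for continuous $f$ with compact support in $\RR\setminus\{0\}$. Near $\beta$, use $\Phi(r)\sim\Phi'(\beta)(r-\beta)$. The resulting profile has norm $\|f\|$, so no mass remains elsewhere. Near $\alpha$, use $\Phi(r)\sim m(\alpha)/(\alpha-r)$. This gives
\[f^\alpha(r)=-\frac{\sqrt{m(\beta)}}{\alpha-\beta}\,\frac{m(\alpha)}r\,f\Big(-\frac{m(\alpha)}r\Big),\]
which has the stated norm.
\end{proof}

Call an orbit of $F$ \emph{good} if three conditions hold. It meets $\{G=0\}$ only in $\Sigma_+\cup\Sigma_-$; its set $\mathcal E$ satisfies the density assumption; and it is non-periodic, unless $A$ has the gap in (A2). Define good orbits of $G$ in the same way.

\begin{lemma}\label{chain}
Assume (A2). For $\mu$-almost every $z$, all orbits used by paths starting at $z$ are good. The operator $\mathcal M$ is a Markov operator preserving $\mu$, and $\mathbb E$ is the projection onto $\ker(1-\mathcal M)$.
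\end{lemma}
\begin{proof}
The flow defines a map $\Sigma\times\RR\to\{F=0\}$ whose critical points lie over $\{F,G\}=0$. By Sard's theorem, the orbits with a tangency form a null set. In (S), so do the lines that meet the singular part of $\partial\Omega$. The density assumption is trivial for periodic orbits and in (S). In the remaining case it holds almost everywhere, by Birkhoff's theorem. An invariant null set meets the transversals $\Sigma_\pm$ in null sets. The maps from one crossing to another preserve $\lambda$, and there are countably many of them. This proves the first assertion.

Together with the two sums in Lemma \ref{intervals}, preservation of $\lambda$ shows that $\mathcal M$ is Markov and preserves $\mu$. If $\mathcal Mu=u$, then
\[\int\sum_{z'}p(z,z')|u(z)-u(z')|^2d\mu(z)=0.\]
All the probabilities \eqref{prob} are positive, so $u=\mathbb Eu$. The converse is clear.
\end{proof}

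\section{Propagation of wave packets}
The operator $T$ is symmetric in $P$ and $Q$. We therefore work near $\Sigma_+$. Near $\Sigma_-$, every definition and statement is understood with $(F,A,P)$ and $(G,B,Q)$ exchanged.

\subsection{Estimates in a normal form}
Near a point of $\Sigma_+$, put $x_1=F$. Let $\xi_1$ solve $\{F,\xi_1\}=1$, with $\xi_1=0$ on $\{G=0\}$. Complete these functions to Darboux coordinates $(x_1,\xi_1,z')$. Then $G=e\xi_1$ with $e>0$, and $\lambda=dz'$ on $\Sigma$.

Such a chart can be quantized; see \cite{Zw} for (S), and \cite{BG,Ch2} together with the Bargmann transform for (K). Precisely, there are a bounded family $U:L^2(\RR^n)\to\mathcal H_h$ and a cutoff $\chi$ in the chart, equal to $1$ on a smaller chart, such that
\begin{equation}\label{fio}
\begin{gathered}
UU^*=\Op(\chi)+O(h),\qquad U^*U=\Op^w(\chi)+O(h),\\
\Op(u)U=U\Op^w(\tilde u)+O(h).
\end{gathered}
\end{equation}
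Here $\Op^w$ is the Weyl quantization, and $\tilde u\in C_b^\infty$ is any function that agrees with $u$ near $\supp\chi$.

Let $X$ and $\Xi$ be bounded, odd, increasing smooth functions of $x_1$ and of $hD_1$, which agree with these on the chart. Let $S=\Op^w(\sqrt e)$, with $e$ extended so as to be bounded below. Then
\[AU=UX+O(h),\qquad BU=US^2\Xi+O(h).\]
These identities and their adjoints give, for $a\ge h$,
\begin{equation}\label{transfer}
\|\one_{|A|\ge a'}U\one_{|X|\le a}\|+\|\one_{|X|\ge a'}U^*\one_{|A|\le a}\|\le Ca/a'.
\end{equation}
The same bound holds for $B$ and $\Xi$. We let $P_0,Q_0$ act in the variable $x_1$.

\begin{lemma}\label{inter}
For $a,b\ge h$ and $y\in L^2(\RR^n)$,
\begin{align*}
\|(PU-UP_0)y\|&\le C\big(\|\one_{|X|\le2a}y\|+(h/a)\|y\|\big),\\
\|(QU-UQ_0)y\|&\le C\big(\|\one_{|\Xi|\le2b}y\|+(h/b)\|y\|\big).
\end{align*}
Consequently, for $f\in\mathcal D$, $w\in L^2(\RR^{n-1})$ and $0\le\ell\le\ell'\le\Lambda$,
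\begin{equation}\label{transport}
\|e^{i(\ell'-\ell)K}U(f_\ell\otimes w)-U(f_{\ell'}\otimes w)\|\le C_f\|w\|\Big(\frac1{1+\ell}+\frac1{1+\Lambda-\ell'}\Big).
\end{equation}
\end{lemma}
\begin{proof}
We prove the bound for $Q$; the one for $P$ is the same with $S=1$. Let $\theta$ be a smooth step, equal to $0$ on $(-\infty,1]$ and to $1$ on $[2,\infty)$. Let $\vartheta\ge\frac12$ be smooth, constant on $(-\infty,0]$, and equal to $s$ for $s\ge1$. Put
\[Z=(1-Q)U\theta(\Xi/b),\qquad \Xi_b=b\,\vartheta(\Xi/b).\]
By the second bound in \eqref{comm}, both $\Xi_b$ and $\Xi\theta(\Xi/b)=\theta(\Xi/b)\Xi_b$ commute with $S$ up to $O(h+h^2/b)=O(h)$. Hence
\[BZ=Z\,S\Xi_bS+O(h).\]
We have $B\le0$ on the range of $1-Q$, while $S\Xi_bS\ge cb$. So \eqref{syl} gives $\|Z\|\le Ch/b$. Likewise $\|QU\theta(-\Xi/b)\|\le Ch/b$. The bound follows on splitting $y$ into $\theta(\Xi/b)y$, $\theta(-\Xi/b)y$ and a remainder.

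The function $f_\ell$ lives at $|x_1|\sim e^{-\ell}$ and $|\xi_1|\sim e^{\ell-\Lambda}$. Put $R=\min(\ell,\Lambda-\ell)$, and choose $a=e^{-\ell-R/2}$ and $b=e^{\ell-\Lambda-R/2}$. Apply the two bounds and \eqref{tails} to $f$, $P_0f$ and $Q_0f$:
\[\|(TU-UT_0)(f_\ell\otimes w)\|\le C(1+R)^{-2}\|f\|_*\|w\|.\]
Now write $\mathsf k$ as a Fourier integral and apply Duhamel's formula to $e^{isT}U-Ue^{isT_0}$. This gives the same bound for $KU-UK_0$, with a constant depending on $f$. A second application of Duhamel's formula, using \eqref{dil}, proves \eqref{transport}.
\end{proof}

\subsection{Passing to the limit}
We take limits along an ultrafilter on an arbitrary index set, along which $h\to0$. Let $\HH$ be the Hilbert space of bounded families $y_h\in\mathcal H_h$, modulo those that tend to zero. Bounded families of operators act on $\HH$. By \eqref{calc}, there is a projection-valued measure $\pi$ on $M$ such that $\Op(u)$ acts as $\int u\,d\pi$ for $u\in C_c^\infty$. On the range of $\pi(M)$, a continuous function $\phi(B)$ acts as $\int\phi(G)\,d\pi$, and similarly for $A$.

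A self-adjoint family $S_h$ is \emph{tight} on $y\in\HH$ if $\lim_{R\to\infty}\lim_h\|\one_{|S_h|>R}\,y_h\|=0$. A \emph{depth} is a family $\ell$ of real numbers with $\ell\to\infty$ and $\Lambda-\ell\to\infty$. For $z\in\Sigma_+$, let $\HH(z,\ell)$ be the space of vectors in the range of $\pi(\{z\})$ on which $e^\ell A$ and $e^{\Lambda-\ell}B$ are tight. Let $\HH'(z,\ell)$ be its intersection with the spectral subspace of $K$ for $J'$.

Take a chart around $z=(0,0,z')$. Let $\mathscr K$ be the space of bounded families $w$ in $L^2(\RR^{n-1})$, modulo null families, such that $\Op^w(u)w=u(z')w$ in the limit for all $u\in C_c^\infty$.

\begin{lemma}\label{middle}
The map $f\otimes w\mapsto U(f_\ell\otimes w)$ is a unitary operator from $L^2(\RR)\otimes\mathscr K$ onto $\HH(z,\ell)$. It intertwines $P_0,Q_0$ with $P,Q$. For any two depths, $e^{i(\ell'-\ell)K}$ maps $\HH'(z,\ell)$ onto $\HH'(z,\ell')$.
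\end{lemma}
\begin{proof}
By \eqref{fio} and \eqref{transfer}, the map is an isometry into $\HH(z,\ell)$. Conversely, let $y\in\HH(z,\ell)$. Then $y=UU^*y$, and both $e^\ell x_1$ and $e^{-\ell}D_1$ are tight on $U^*y$. Products of cutoffs in $x_1$ and $D_1$ are compact on $L^2(\RR)$. So $U^*y$ is a limit of finite sums of vectors $f_\ell\otimes w$, with $w\in\mathscr K$.

The intertwining follows from Lemma \ref{inter}, with $a=b=Rh$ and $R\to\infty$. In particular, $\mathcal D\otimes\mathscr K$ has dense image in $\HH'(z,\ell)$. The last assertion then follows from \eqref{transport}.
\end{proof}

\subsection{Passage along an orbit}
\begin{proposition}\label{scatter}
Let $z\in\Sigma_+$ lie on a good orbit $\gamma$ of $F$. Let $\ell,\ell'$ be depths, and let $y\in\HH'(z,\ell)$. Then
\[e^{i(\Lambda-\ell+\ell')K}y=\sum_{\tilde z\in\gamma\cap\Sigma_-}y_{\tilde z},\]
where $y_{\tilde z}\in\HH'(\tilde z,\ell')$ and $\|y_{\tilde z}\|^2=p(z,\tilde z)\|y\|^2$.
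\end{proposition}
\begin{proof}
\emph{The model on the orbit.} The commutators $[A/h,\Op(u)]$ are bounded. So the subspace on which $A/h$ is tight reduces $\pi$. Let $\HH_\gamma$ be its intersection with the range of $\pi(\gamma)$. On $\HH_\gamma$, the operators $e^{itA/h}$ define a strongly continuous group $e^{itD}$, and $\phi(A/h)$ acts as $\phi(D)$ for $\phi\in C_0(\RR)$. By Egorov's theorem, this group translates $\pi$ along $\gamma$.

Suppose that $\gamma$ is not periodic. The Stone--von Neumann--Mackey theorem \cite{Ma} identifies $\HH_\gamma$ with $L^2(\RR_r)\otimes\mathcal K$, for some Hilbert space $\mathcal K$. Here $D=-i\partial_r$, and $\pi$ is the spectral measure of $r$. Neither $D$ nor $r$ has eigenvalues. Hence $P$ acts as the Cauchy--Szeg\H o projection $Q_0$, and $Q$ acts as $\one_{\mathcal E}$. By \eqref{calc}, $dG/dr=-\{F,G\}$. So $z$ is a right endpoint $\beta$, and the points of $\gamma\cap\Sigma_-$ are the left endpoints $\alpha$.

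Suppose that $\gamma$ has period $t_\gamma$. The gap ensures that $P$ acts as $\one_{D\ge0}$. Put $D'=(2\pi/t_\gamma)\lfloor t_\gamma D/2\pi\rfloor$. Then $D-D'$ is a bounded function of $e^{it_\gamma D}$, so it commutes with $\pi$. Applied to $D'$, Mackey's theorem identifies $\HH_\gamma$ with $L^2(S^1)\otimes\mathcal K$. Under this identification $P=\one_{D'\ge0}$ is the Cauchy--Szeg\H o projection of the circle. The Cayley transform now gives the same description of $P$ and $Q$ as before. It is smooth near the crossings, so it does not affect the concentration properties used below.

\emph{The incoming wave.} By Lemma \ref{middle}, we may assume that $y$ is a finite sum of vectors $U(f_\ell\otimes w)$, with $f\in\mathcal D$ and $w\in\mathscr K$. Put $\hat y=e^{i(\Lambda-\ell)K}y$. For fixed $R$, let $y^R$ be the same sum with $\ell$ replaced by $\Lambda-R$. By \eqref{transport},
\[\|e^{-iRK}\hat y-y^R\|\le C/R\quad\text{in }\HH.\]
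The vector $y^R$ belongs to $\HH_\gamma$. Its $\pi$-spectral measure is carried by the segment of $\gamma$ through $z$ in the chart. By \eqref{transfer}, $e^R(r-\beta)$ and $e^{-R}D$ are tight on $y^R$, uniformly in $R$.

By compactness, as in Lemma \ref{middle}, $y^R$ is therefore approximated uniformly by finite sums $\sum_j(g^j)_R(\cdot-\beta)\otimes k^j_R$. Here the profiles $g^j$ do not depend on $R$, and the $k^j_R\in\mathcal K$ are bounded. Item 1 of Lemma \ref{intervals} shows that the distance from $y^R$ to the range of $V_\beta\otimes1$ tends to zero. This range is closed and reduces $P$ and $Q$, and hence $K$. It follows that $\hat y=(V_\beta\otimes1)g$ for some $g\in L^2(\RR)\otimes\mathcal K$.

\emph{The outgoing wave.} The map $V_\beta$ intertwines the pair $(Q_0,1-P_0)$ with $(P,Q)$. By Section \ref{half},
\[e^{iRK}\hat y=(V_\beta\otimes1)g_{-R}.\]
Apply item 2 of Lemma \ref{intervals}. As $R\to\infty$, this vector splits into pieces concentrating at the points $\alpha$. The piece at $\alpha$ has squared norm $p(\beta,\alpha)\|y\|^2$, and both $e^RB$ and $e^{-R}A/h$ are tight on it. Since $\sum_\alpha p(\beta,\alpha)=1$, the pieces exhaust the norm.

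The iterated limit, first in $h$ and then in $R$, is again a limit along an ultrafilter. Its Hilbert space $\widetilde\HH$ contains $\HH$. In this limit $R$ is a depth, and the piece at $\tilde z$ belongs to $\widetilde\HH(\tilde z,R)$. These spaces are mutually orthogonal and invariant under $K$. So the piece in fact belongs to $\widetilde\HH'(\tilde z,R)$.

Now apply Lemma \ref{middle} in $\widetilde\HH$, with time $\ell'-R$. We obtain the asserted decomposition in $\widetilde\HH$. Its terms equal $\pi(\{\tilde z\})e^{i(\Lambda-\ell+\ell')K}y$, so they lie in $\HH$.
\end{proof}

\begin{corollary}\label{packet}
Assume (A2) and (A3). For $\mu$-almost every $z$ the following holds. Let $0<s<1$ and $\sigma\ge0$, with $s+\sigma\notin\mathbb Z$, and let $y\in\HH'(z,s\Lambda)$. Then, for all $u\in C_b^\infty(M)$,
\[\langle\Op(u)e^{i\sigma\Lambda K}y,e^{i\sigma\Lambda K}y\rangle=\big(\mathcal M^{\lfloor s+\sigma\rfloor}u\big)(z)\,\|y\|^2.\]
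\end{corollary}
\begin{proof}
Apply Proposition \ref{scatter} successively, $\lfloor s+\sigma\rfloor$ times. If this number is zero, use Lemma \ref{middle} instead. Lemma \ref{chain} ensures that all the orbits involved are good. We obtain one vector for each path. It is localized at the end of the path, and its squared norm is $\|y\|^2$ times the probability of the path. By (A3), at every stage these vectors are localized at distinct points. So they are orthogonal, their sum converges, and there are no cross terms.
\end{proof}

\section{Proof of Theorems \ref{egorov} and \ref{qe}}
It remains to express the spectral projections of $T$ through wave packets. Fix a real function $g\in C_c^\infty(J')$, and define $f^\pm\in\mathcal D$ by
\[f^\pm(x)=\frac1{2\pi}\int g(\kappa)\,x_\pm^{-1/2+i\kappa}\,d\kappa.\]
By Plancherel's theorem in the variable $\log|x|$,
\begin{equation}\label{res}
\sum_\pm\int_\RR|f^\pm_\ell\rangle\langle f^\pm_\ell|\,d\ell=g(K_0)^2,\qquad \|f^\pm\|^2=\frac1{2\pi}\int g^2.
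\end{equation}
In a chart, let $e_{z'}\in L^2(\RR^{n-1})$ be the normalized Gaussian coherent state at $z'$. For $z=(0,0,z')$, put $y^\pm_{z,\ell}=U(f^\pm_\ell\otimes e_{z'})$. For fixed $z$ and $0<s<1$, the family $y^\pm_{z,s\Lambda}$ belongs to $\HH'(z,s\Lambda)$. For $u$ supported in the smaller chart, define
\[\mathcal R_u=N\sum_\pm\int_0^\Lambda\!\!\int_\Sigma u(z)\,|y^\pm_{z,\ell}\rangle\langle y^\pm_{z,\ell}|\,d\lambda(z)\,d\ell.\]

\begin{lemma}\label{resolution}
With $\Pi=\Pi_{J'}$, we have $\|g(K)^2\Op(u)\Pi-\mathcal R_u\|_1=o(N\Lambda)$.
\end{lemma}
\begin{proof}
In the limit, $y^\pm_{z,s\Lambda}$ has spectral support in $\supp g$. So dominated convergence gives $\|\mathcal R_u(1-\Pi)\|_1=o(N\Lambda)$. Let $u'$ be the restriction of $u$ to $\Sigma$. The usual resolution of the identity by coherent states gives
\[\mathcal R_u=U\Big(\sum_\pm\int_0^\Lambda|f^\pm_\ell\rangle\langle f^\pm_\ell|\,d\ell\otimes\Op^w(u')\Big)U^*+O(h).\]
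In particular $\mathcal R_u$ is bounded. By item 1 of Lemma \ref{support}, it suffices to prove that $g(K)^2\Op(u)y-\mathcal R_uy\to0$ for every family $y$ of unit vectors in the subspace of item 2.

Call a bounded family in $L^2(\RR^n)$ \emph{interior} if, for every fixed $R$, its parts in $|x_1|\le Rh$ and in $|\xi_1|\le Rh$ tend to zero. By \eqref{transfer}, $U^*y$ is interior. Interior families are preserved by $P_0$ and $Q_0$, because
\[\|\one_{|x|\le1}Q_0\one_{|x|\ge R}\|=\|\one_{|D|\le1}P_0\one_{|D|\ge R}\|=O(R^{-1/2}).\]
By Lemma \ref{inter}, $U$ intertwines $P_0,Q_0$ with $P,Q$ on interior families, up to $o(1)$. So it intertwines $g(K_0)^2$ with $g(K)^2$ on them.

Since $Ay$ and $By$ tend to zero, \eqref{fio} gives $\Op(u)y=U(1\otimes\Op^w(u'))U^*y+o(1)$. Therefore
\[g(K)^2\Op(u)y=U\big(g(K_0)^2\otimes\Op^w(u')\big)U^*y+o(1).\]
Insert \eqref{res}. The range $\ell>\Lambda$ contributes $o(1)$, because $U^*y$ has no mass in $|x_1|\le Rh$. The range $\ell<0$ contributes $o(1)$, because $U^*y$ has no mass in $|\xi_1|\le Rh$.
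\end{proof}

\begin{proof}[Proof of Theorem \ref{egorov}]
Given $\delta>0$, take the set $\mathcal C$ of Lemma \ref{support} for $J'$. Enlarge it so that $\lambda(\Sigma\setminus\mathcal C)\le\delta$. Choose finitely many functions $u_\iota\ge0$, each supported in a chart, whose sum is at most $1$ and equals $1$ near $\mathcal C$. Then Lemmas \ref{support} and \ref{resolution}, with the Cauchy--Schwarz inequality, give
\[\Big\|g(K)^2-\sum_\iota\mathcal R_{u_\iota}\Big\|_1\le\big(C\sqrt\delta+o(1)\big)N\Lambda.\]

Let $W$ be a bounded family of operators. Suppose that, in each chart and for almost every $(z,s)$,
\[\langle Wy^\pm_{z,s\Lambda},y^\pm_{z,s\Lambda}\rangle\to\mathsf w(z,s)\|f^\pm\|^2.\]
Apply dominated convergence, and then let $\delta\to0$. We obtain
\begin{equation}\label{trace}
\frac{\Tr\big(Wg(K)^2\big)}{N\Lambda}\to\frac1\pi\int g^2\cdot\int_0^1\!\!\int_\Sigma\mathsf w(z,s)\,d\lambda(z)\,ds.
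\end{equation}
Taking $W=1$ and varying $g$ gives $d\sim\pi^{-1}|J|\lambda(\Sigma)N\Lambda$. It also shows that $\|\Pi_J-g(K)^2\|_1/d$ can be made arbitrarily small in the limit, with $0\le g\le 1$ supported in the interior of $J$.

For such $g$, take
\[W=\Pi_J\,e^{-i\sigma\Lambda K}\Op(u)\,e^{i\sigma\Lambda K}\,\Pi_J\Op(v).\]
In the limit, $\Op(v)$ multiplies $y^\pm_{z,s\Lambda}$ by $v(z)$, and $\Pi_J$ fixes it. Corollary \ref{packet} gives
\[\mathsf w(z,s)=\big(\mathcal M^{\lfloor s+\sigma\rfloor}u\big)(z)\,v(z)\]
along every ultrafilter, and hence as an ordinary limit. Finally, $\Tr(W\Pi_J)$ is the sum in the theorem. Letting $g^2$ increase to the indicator function of the interior of $J$ in \eqref{trace} completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{qe}]
Consider the positive measures
\[\varrho_h=\frac1d\sum_{j,l}|u_{jl}|^2\,\delta_{\Lambda(\kappa_l-\kappa_j)}.\]
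Apply Theorem \ref{egorov} with $v=\bar u$. The Fourier transforms of $\varrho_h$ converge pointwise to the continuous function determined by
\[c(\sigma)=\int_0^1\langle\mathcal M^{\lfloor s+\sigma\rfloor}u,u\rangle\,ds\quad(\sigma\ge0),\qquad c(-\sigma)=\overline{c(\sigma)}.\]
By L\'evy's theorem, $\varrho_h$ converges weakly to a measure $\varrho$ with Fourier transform $c$. The mean ergodic theorem and Lemma \ref{chain} give
\[\varrho(\{0\})=\lim_{R\to\infty}\frac1{2R}\int_{-R}^Rc(\sigma)\,d\sigma=\|\mathbb Eu\|^2.\]
This is \eqref{var}. In the jointly ergodic case, apply \eqref{var} to $u-\int_\Sigma u\,d\mu$ and keep only the diagonal terms. This gives \eqref{shn}.
\end{proof}

\section{Concluding remarks}
Assumption (A3) is used only in Corollary \ref{packet}. Without it, Proposition \ref{scatter} still describes each step, but different paths can interfere. Their relative phases should involve the actions of closed polygons whose sides follow the two flows in turn. We have not analysed this regime, and we have not proved that (A3) is generic when the chain branches.

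Our results concern almost all principal vectors, and they give no rate of convergence. They suggest a finer statement: the numbers $\kappa_j$ should satisfy a Bohr--Sommerfeld rule for a unitary quantization of the chain. In the setting of Corollary \ref{billiard}, the level statistics of Slepian's eigenvalues would then reflect those of the quantized billiard map. This remains open.

\end{document}
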